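\documentclass[reqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{propos}[lemma]{Proposition}
\newtheorem{problem}[lemma]{Problem}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hi}{H^{\infty}}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\inni}{\mathfrak{I}^{*}}
\newcommand{\cni}{CN^{*}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Sel}{\mathcal{S}}
\newcommand{\Dy}{\mathcal{D}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Uniform approximation of inner functions by interpolating Blaschke products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that the interpolating Blaschke products are uniformly dense in the set of
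inner functions, which answers a question of Garnett and Jones. More precisely, within
distance $\eps\le 1/2$ of any inner function there is a Blaschke product $b$ such that
$|b(z)|+(1-|z|^2)|b'(z)|\ge\eps^C$ on the whole disk, where $C$ is an absolute constant,
and the two functions are joined by a path of inner functions. It follows that every
nonzero model space has a Riesz basis of reproducing kernels. The proof combines an
interpolation theorem for bounded functions in model spaces with Brouwer's fixed point
theorem.
\end{abstract}

{\renewcommand{\thefootnote}{}\footnotetext{2020 Mathematics Subject Classification:
primary 30J10, secondary 30H05, 30J05. Key words: inner functions, interpolating Blaschke
products, uniform approximation, model spaces.}}

\section{Introduction}

We write $\Hi$ for the algebra of bounded analytic functions on the unit disk $\D$,
normed by the supremum, and we identify its elements with their boundary values on the
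circle $\T$. A function $u\in\Hi$ is inner when $|u|=1$ almost everywhere on $\T$. The
basic examples are the Blaschke products
$$
b(z)=\lambda z^m\prod_n\frac{\ov z_n}{|z_n|}\,\frac{z_n-z}{1-\ov z_nz},
\qquad |\lambda|=1,\quad \sum_n(1-|z_n|)<\infty ,
$$
where the product may be finite or empty. The zeros of $b$, listed with multiplicity,
will be denoted by $Z(b)$. By Frostman's theorem \cite[Ch.~II]{gar}, the Blaschke
products are uniformly dense in the set of inner functions.

A Blaschke product $b$ is interpolating if its zeros are simple and every bounded
function on $Z(b)$ is the restriction of a function in $\Hi$. According to Carleson
\cite{car}, this happens exactly when $(1-|a|^2)|b'(a)|$ is bounded away from zero for
$a\in Z(b)$. Finite products of interpolating Blaschke products are known as
Carleson-Newman Blaschke products. They are the Blaschke products for which
$\mu_b=\sum_{a\in Z(b)}(1-|a|)\delta_a$ is a Carleson measure. In 1981 Garnett
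\cite[Ch.~X]{gar} and Jones \cite{jon1} asked whether Frostman's theorem can be
strengthened as follows.

\begin{problem}\label{p1}
Is every inner function a uniform limit of interpolating Blaschke products?
\end{problem}

Two weaker forms of the question have also been studied (see \cite{h-n}, \cite{n-s} and
\cite[p.~92]{seip}). The second one is due to Nikolskii \cite{nik}, and it comes from the
search for bases of reproducing kernels in model spaces.

\begin{problem}\label{p2}
Is every inner function a uniform limit of products $bh$, with $b$ an interpolating
Blaschke product and $h$ invertible in $\Hi$?
\end{problem}

\begin{problem}\label{p3}
If $u$ is inner, can one find an interpolating Blaschke product $b$ for which both
$\dist(u\ov b,\Hi)$ and $\dist(b\ov u,\Hi)$ are smaller than $1$?
\end{problem}

Several partial results are known. Jones \cite{jon1} approximated unimodular functions on
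$\T$ by quotients of interpolating Blaschke products. Marshall and Stray \cite{m-s}
settled Problem \ref{p1} for Carleson-Newman Blaschke products. Garnett and Nicolau
\cite{g-n} showed that the interpolating Blaschke products span a dense subspace of
$\Hi$, and {\O}yma \cite{oy} showed that their closed convex hull contains a ball around
the origin. Closest to the present paper are \cite{h-n} and \cite{n-s}. In the first one,
Hjelle and Nicolau proved that the modulus of an inner function is a uniform limit on
$\D$ of moduli of interpolating Blaschke products. To describe the second, let $\inni$ be
the set of products $uh$ with $u$ inner and $h$ invertible in $\Hi$, and let $\cni$ be
the subset where $u$ is a Carleson-Newman Blaschke product. The main theorem of Nicolau
and Su\'arez \cite[Thm.~3.7]{n-s} states that each inner function is joined to some
element of $\cni$ by a path in $\inni$. They asked whether the path can be a single
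segment, and whether it can end at a Carleson-Newman Blaschke product. As far as we know,
the three problems above have remained open; the first is listed as such in the recent
paper \cite{hhwx}.

Here we answer all these questions in the affirmative. Our main result, Theorem
\ref{main}, provides an absolute constant $C$ such that for every inner function $u$ and
every $0<\eps\le1/2$ there is an interpolating Blaschke product $b$ with
$$
\|u-b\|_\infty\le\eps\qquad\text{and}\qquad
|b(z)|+(1-|z|^2)|b'(z)|\ge\eps^C\quad(z\in\D).
$$
The Carleson norm of $\mu_b$ is at most a constant times $\log(1/\eps)$, and this order
is the best possible whenever $u$ is not a Carleson-Newman Blaschke product. Moreover,
$u$ and $b$ are joined by a path that consists of inner functions and stays within
distance $\eps$ of $u$.

In \cite{h-n} and \cite{n-s} the zeros of $b$ are placed on a Carleson contour of $u$. We
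do not prescribe the zeros at all. Instead we consider the inner functions
$$
v_g=\frac{u+g}{1+u\ov g},\qquad g\in\Hi\cap u\ov{\Hi},\quad\|g\|_\infty\le\eps ,
$$
which are parametrized by a convex set, and which reduce to Frostman shifts when $g$ is
constant. If the zeros of $v_g$ are too concentrated somewhere, a stopping time argument
finds a nonempty interpolating set, with absolute constants, on which $|u+g|$ is much
smaller than $\eps$. By interpolation there is another parameter $f$ for which $|u+f|$ is
at least a fixed multiple of $\eps$ on that set. Of course $u+f$ may now be small
elsewhere. The point is that, when $u$ is a finite Blaschke product, the passage from $g$
to $f$ can be made continuous, and at a fixed point the selected set has to be empty. The
estimates do not depend on the degree of $u$, so they survive a passage to the limit.

Section 2 is devoted to the interpolation theorem. The stopping time and fixed point
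arguments are in Section 3. In Section 4 we separate the zeros and prove the main result,
and Section 5 collects some consequences and questions.

\section{Interpolation by bounded functions in a model space}

Let $\rho(z,w)=|z-w|/|1-\ov wz|$ and $\beta=\log\frac{1+\rho}{1-\rho}$ be the
pseudohyperbolic and hyperbolic distances in $\D$, and put
$$
\sigma(z,w)=1-\rho(z,w)^2=\frac{(1-|z|^2)(1-|w|^2)}{|1-\ov wz|^2}
=\cosh^{-2}\frac{\beta(z,w)}2 .
$$
The last expression and the triangle inequality give
\begin{equation}\label{har}
\sigma(z,a)\le e^{\beta(z,w)}\sigma(w,a),\qquad z,w,a\in\D .
\end{equation}
For a Blaschke product $b$ we set
$$
\Sigma_b(z)=\sum_{a\in Z(b)}\sigma(z,a),\qquad \Lambda(b)=\sup_{z\in\D}\Sigma_b(z).
$$
The dyadic arcs are the sets $I=\{e^{2\pi it}:j2^{-k}\le t<(j+1)2^{-k}\}$, with $k\ge0$
and $0\le j<2^k$. We write $|I|=2^{-k}$ and $Q(I)=\{r\xi:\xi\in I,\ 1-|I|\le r<1\}$.
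Every arc is covered by two dyadic arcs of comparable length, so
\cite[VI, Lemma 3.3]{gar} says that, with absolute constants,
\begin{equation}\label{carl}
\Lambda(b)\asymp\sup_{I\ \mathrm{dyadic}}\frac{\mu_b(Q(I))}{|I|}.
\end{equation}
Finally, for $f$ analytic in $\D$ we use the notation
$$
Df(z)=(1-|z|^2)|f'(z)|,\qquad \mathcal Mf(z)=\max\{|f(w)|:\rho(w,z)\le1/2\}.
$$
The following estimates are standard.

\begin{lemma}\label{basic}
Let $b$ be a Blaschke product and $z\in\D$. Then
\begin{enumerate}
\item[{\rm(1)}] $|b(z)|\le\exp(-\Sigma_b(z)/2)$.
\item[{\rm(2)}] If $\rho(z,a)\ge r>0$ for all $a\in Z(b)$, then
$$
|b(z)|\ge\exp\Big(-\frac{\Sigma_b(z)}{2r^2}\Big)\quad\text{and}\quad
Db(z)\le\frac{\Sigma_b(z)}r\,|b(z)|.
$$
\item[{\rm(3)}] $\exp(-2\Sigma_b(z))\le\mathcal Mb(z)\le\exp(-\Sigma_b(z)/6)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bounds for $|b(z)|$ follow from $1-x\le\log(1/x)\le(1-x)/x$, with $x=\rho(z,a)^2$.
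Logarithmic differentiation gives $Db(z)/|b(z)|\le\sum_a\sigma(z,a)/\rho(z,a)$, which
completes (2). The upper bound in (3) follows from (1) and \eqref{har}, since
$e^\beta\le3$ when $\rho\le1/2$. For the lower bound we can assume by conformal
invariance that $z=0$. The mean of $\log|b|$ on the circle $|w|=1/2$ is then
$\sum_a\log\max(|a|,1/2)\ge-2\sum_a(1-|a|^2)$.
\end{proof}

A finite set $Z\subset\{1/2\le|z|<1\}$ will be called $M$-admissible if
$\sum_{a\in Z}\sigma(z,a)\le M$ for all $z\in\D$, and
\begin{equation}\label{sep}
|a-a'|\ge\tfrac12\max(1-|a|,1-|a'|)\quad\text{for distinct }a,a'\in Z .
\end{equation}
Given such a set, enumerate it so that $|z_1|\le\dots\le|z_m|$ and put
$$
d_j=1-|z_j|,\qquad\Delta_j=\{z:|z-z_j|<d_j/8\},\qquad\Gamma_j=\partial\Delta_j .
$$
Let $\Delta=\bigcup\Delta_j$ and $\Gamma=\bigcup\Gamma_j$. The closed disks
$\ov\Delta_j$ are pairwise disjoint and lie in $\D\setminus\{0\}$. Since
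$|1-\ov z_kz|\le2d_k+|z-z_k|$,
\begin{equation}\label{far}
\rho(z,z_k)\ge1/17\quad\text{for }z\in\D\setminus\Delta_k .
\end{equation}
The reflections in $\T$ of a set $E$ and of a function $F$ are denoted by
$E^\#=\{1/\ov z:z\in E\}$ and $F^\#(z)=\ov{F(1/\ov z)}$. Thus $F^\#=\ov F$ on $\T$.

We shall use the functions
$$
E_j(z)=\Big(\frac{1-|z_j|^2}{1-\ov z_jz}\Big)^2
\exp\Big(-\sum_{k\ge j}(1-|z_k|^2)\frac{1+\ov z_kz}{1-\ov z_kz}\Big),
$$
which are analytic off $Z^\#$ on the Riemann sphere. They come from the interpolation
formula of Jones \cite{jon2} (see also \cite{nos}). Inside the disk the next lemma is his
estimate. We need to observe that it persists on $\Gamma^\#$.

\begin{lemma}\label{jones}
If $Z$ is $M$-admissible, there is $C=C(M)$ such that $\sum_j|E_j|\le C$ on
$\ov\D\cup\Gamma^\#$, and $|E_j|\ge1/C$ on $\ov\Delta_j$ for every $j$.
\end{lemma}

\begin{proof}
Write
$$
t_k(z)=\frac{(1-|z_k|^2)^2}{|1-\ov z_kz|^2},\qquad
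s_k(z)=\frac{(1-|z_k|^2)(1-|z|^2)}{|1-\ov z_kz|^2}.
$$
Since $1-|z_k|^2|z|^2=(1-|z_k|^2)+|z_k|^2(1-|z|^2)$, we have
$$
|E_j|=t_j\exp\Big(-\sum_{k\ge j}t_k-\sum_{k\ge j}|z_k|^2s_k\Big).
$$
On $\ov\D$ the sum $\sum_k|s_k|$ is at most $M$. If $z=1/\ov w$ with $w\in\Gamma$, then
$|s_k(z)|=\sigma(w,z_k)/\rho(w,z_k)^2$, and by \eqref{far} the sum is at most $289M$.
Hence, on $\ov\D\cup\Gamma^\#$,
$$
\sum_j|E_j|\le e^{289M}\sum_jt_j\exp\Big(-\sum_{k\ge j}t_k\Big)
\le e^{289M}\int_0^\infty e^{-t}\,dt ,
$$
because the middle sum is a lower Riemann sum for $e^{-t}$. Now let $z\in\ov\Delta_j$.
Then $t_j(z)\ge1/9$. For $k\ge j$ we have $1-|z_k|^2\le2d_j\le3(1-|z|^2)$, that is,
$t_k(z)\le3s_k(z)$. Therefore $|E_j(z)|\ge e^{-4M}/9$.
\end{proof}

For an inner function $u$ let
$$
\K(u)=\{g\in\Hi:u\ov g\in\Hi\}.
$$
This is the space of bounded functions in the model space $H^2\ominus zuH^2$. If
$g\in\K(u)$, we denote by $g^*$ the function of $\Hi$ with boundary values $u\ov g$.
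Clearly $g^*\in\K(u)$ and $\|g^*\|_\infty=\|g\|_\infty$.

Interpolation in model spaces at points where $u$ is small is classical for the $H^2$
norm \cite{hnp}. For the supremum norm, smallness at the points themselves is not enough,
as Dyakonov's results \cite{dya} show. It turns out that smallness on the disks
$\Delta_j$ is.

\begin{theo}\label{interp}
For each $M>0$ there are $\eps_0>0$ and $C_0\ge1$ with the following property. Let
$Z=\{z_1,\dots,z_m\}$ be $M$-admissible, and let $u$ be an inner function with
$|u|\le\eps_0$ on $\ov\Delta$. Then for any complex numbers $w_1,\dots,w_m$ there is
$g\in\K(u)$ such that $g(z_j)=w_j$ for all $j$ and $\|g\|_\infty\le C_0\max_j|w_j|$.
\end{theo}

\begin{proof}
In this proof $C$ stands for constants that depend only on $M$. It suffices to find, when
$\max|w_j|\le1$, a function $g\in\K(u)$ with $\|g\|_\infty\le C$ and
$|g(z_j)-w_j|\le1/2$ for all $j$. Indeed, $\K(u)$ is a closed subspace of $\Hi$, so we
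can then correct the errors repeatedly and sum a geometric series.

Let $B_j$ be a Blaschke product with zeros $Z\setminus\{z_j\}$. By \eqref{far} and Lemma
\ref{basic}, $|B_j|\ge1/C$ on $\Gamma\cup\{z_j\}$, and by reflection $|B_j|\le C$ on
$\Gamma^\#$. The function
$$
F_0=\sum_jw_j\frac{E_jB_j}{E_j(z_j)B_j(z_j)}
$$
is analytic off $Z^\#$ on the sphere and satisfies $F_0(z_j)=w_j$. By Lemma \ref{jones},
$|F_0|\le C$ on $\T\cup\Gamma^\#$.

Orient the circles $\Gamma_j$ counterclockwise. For a continuous function $p$ on
$\Gamma$, with supremum norm $\|p\|$, define
$$
Tp(z)=\sum_j\frac{E_j(z)}{2\pi i}\int_{\Gamma_j}\frac{p(\zeta)}{E_j(\zeta)}\,
\frac{d\zeta}{\zeta-z}.
$$
This function is analytic off $\Gamma\cup Z^\#$ on the sphere. The distance from
$\Gamma_j$ to $\T\cup\Gamma^\#\cup Z$ is at least the radius $d_j/8$ of $\Gamma_j$, so
Lemma \ref{jones} yields
\begin{equation}\label{Tb}
|Tp|\le C\|p\|\quad\text{on }\T\cup\Gamma^\#\cup Z .
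\end{equation}
Consequently $Rp=(u\,(Tp)^\#)|_\Gamma$ defines a real-linear operator on the continuous
functions on $\Gamma$, of norm at most $C\eps_0$. If $\eps_0$ is small, this norm is at
most $1/2$, and we can put
$$
q=(\mathrm{Id}-R^2)^{-1}\big((uF_0^\#)|_\Gamma\big),\qquad p=Rq .
$$
Then $\|p\|+\|q\|\le C\eps_0$ and $q=uF_0^\#+Rp$ on $\Gamma$. In terms of $F_1=F_0+Tp$
and $F_2=Tq$, this means that
\begin{equation}\label{jump}
p=uF_2^\#\quad\text{and}\quad q=uF_1^\#\quad\text{on }\Gamma .
\end{equation}
The functions $F_1^\#$ and $F_2^\#$ are analytic in a neighborhood of
$\ov\D\setminus Z$. In particular $p$ and $q$ are smooth. By the jump formula for Cauchy
integrals, $F_1$ and $F_2$ extend continuously to $\Gamma$ from each side, and the limit
from $\Delta$ minus the limit from $\D\setminus\ov\Delta$ equals $p$ for $F_1$ and $q$
for $F_2$. Thus, by \eqref{jump}, the functions
$$
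g=\begin{cases}F_1&\text{in }\Delta,\\ F_1+uF_2^\#&\text{in }\D\setminus\ov\Delta,
\end{cases}
\qquad
\tilde g=\begin{cases}F_2&\text{in }\Delta,\\ F_2+uF_1^\#&\text{in }\D\setminus\ov\Delta
\end{cases}
$$
extend continuously across $\Gamma$, and hence are analytic in $\D$. They are bounded,
since $F_1$ and $F_2$ are analytic in a neighborhood of $\T$. Almost everywhere on $\T$,
$$
u\ov g=u\,\ov{(F_1+u\ov F_2)}=u\ov F_1+F_2=\tilde g ,
$$
so $g\in\K(u)$. Finally, \eqref{Tb} gives $|g|\le|F_1|+|F_2|\le C$ on $\T$, and
$|g(z_j)-w_j|=|Tp(z_j)|\le C\eps_0$, which is at most $1/2$ if $\eps_0$ is small enough.
\end{proof}

\section{On the zeros of a perturbed Blaschke product}

Let $\Dy_N$ be the family of dyadic arcs with $|I|\ge2^{-N}$. We denote by $\hat I$ the
parent of $I$, and we give the whole circle a fictitious parent $\hat\T$.

The next lemma selects arcs carrying a large mass, in a way that depends
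semicontinuously on a parameter. Its proof starts from a stopping time with two
thresholds, as in the version of Carleson's contour given in \cite{n-s0} and
\cite[Lemma 2]{h-n}. That selection is unstable under small changes of the masses, so we
average it and then select a second time.

\begin{lemma}\label{select}
Let $X$ be a compact metric space and $L>0$. For $I\in\Dy_N$ let $m_I:X\to[0,\infty)$ be
continuous, and suppose that $m_I\ge m_{I'}+m_{I''}$ whenever $I',I''\in\Dy_N$ are the
two halves of $I$. Then there are families $\Sel(x)\subset\Dy_N$, $x\in X$, such that
\begin{enumerate}
\item[{\rm(a)}] for each $I\in\Dy_N$, the set $\{x\in X:I\in\Sel(x)\}$ is closed,
\item[{\rm(b)}] $m_I(x)\ge L|I|$ if $I\in\Sel(x)$,
\item[{\rm(c)}] $\sum_{I\in\Sel(x),\,I\subset J}|I|\le22|J|$ for every dyadic arc $J$,
\item[{\rm(d)}] if $\Sel(x)$ is empty, then $m_I(x)<5L|I|$ for all $I\in\Dy_N$.
\end{enumerate}
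\end{lemma}

\begin{proof}
All the arcs below belong to $\Dy_N$; notice that (c) is trivial for shorter $J$. We
first construct continuous functions $\chi_I:X\to[0,1]$, with $\chi_{\hat\T}=0$, such
that
\begin{equation}\label{chi1}
\chi_I(x)=0\ \text{ if }m_I(x)\le L|I|,\qquad\chi_I(x)=1\ \text{ if }m_I(x)\ge5L|I|,
\end{equation}
and
\begin{equation}\label{chi2}
\sum_{I\subset J}|\chi_I(x)-\chi_{\hat I}(x)|\,|I|\le4|J|\quad\text{for every }J .
\end{equation}

Fix $y\in X$. Starting from $c^y_{\hat\T}=0$, define recursively
$$
c^y_I=\begin{cases}1&\text{if }m_I(y)\ge4L|I|,\\ 0&\text{if }m_I(y)\le2L|I|,\\
c^y_{\hat I}&\text{otherwise.}\end{cases}
$$
Say that $I$ is a jump if $c^y_I\ne c^y_{\hat I}$. Given $J$, let $\mathcal G_1$ consist
of the maximal jumps contained in $J$, and let $\mathcal G_{k+1}$ consist of the maximal
jumps strictly contained in an arc of $\mathcal G_k$. The total lengths $\ell_k$ of these
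families satisfy $|J|\ge\ell_1\ge\ell_2\ge\cdots$. The value of $c^y$ is the same on all
the arcs of $\mathcal G_k$, and it alternates with $k$. When it is $0$, we have
$m_I(y)\le2L|I|$ on $\mathcal G_k$ and $m_I(y)\ge4L|I|$ on $\mathcal G_{k+1}$, so that
$$
4L\ell_{k+1}\le\sum_{I\in\mathcal G_{k+1}}m_I(y)\le\sum_{I\in\mathcal G_k}m_I(y)
\le2L\ell_k .
$$
It follows that $\ell_{k+2}\le\ell_k/2$ for all $k$, and $\sum\ell_k\le4|J|$. In other
words, the numbers $c^y_I$ satisfy \eqref{chi2}.

The set $O_y=\{x:|m_I(x)-m_I(y)|<L|I|\text{ for all }I\}$ is an open neighborhood of $y$.
If $x\in O_y$, then $c_I^y=0$ when $m_I(x)\le L|I|$, and $c_I^y=1$ when
$m_I(x)\ge5L|I|$. Cover $X$ by finitely many sets $O_{y_k}$, take a continuous partition
of unity $\{\psi_k\}$ subordinate to this cover, and put
$\chi_I(x)=\sum_k\psi_k(x)c_I^{y_k}$. Then \eqref{chi1} holds, and \eqref{chi2} follows
by convexity.

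Now let $V_{\hat\T}=0$ and
$$
V_I(x)=V_{\hat I}(x)+|\chi_I(x)-\chi_{\hat I}(x)|+\frac1{N+1}.
$$
Say that $I$ is marked at $x$ if the closed interval $[V_{\hat I}(x),V_I(x)]$ contains an
integer multiple of $1/2$, and define
$$
\Sel(x)=\{I:I\text{ is marked at }x\text{ and }\chi_I(x)\ge1/2\}.
$$
Both conditions are closed in $x$, which gives (a), and (b) is a consequence of
\eqref{chi1}. In the rest of the proof $x$ is fixed and omitted.

Let $\omega\subset J$ be an arc of length $2^{-N}$. The intervals $[V_{\hat I},V_I]$ with
$\omega\subset I\subset J$ are consecutive and have positive length, so no point belongs
to more than two of them. Their union is $[V_{\hat J},V_\omega]$, which contains at most
$2(V_\omega-V_{\hat J})+1$ multiples of $1/2$. Hence at most $4(V_\omega-V_{\hat J})+2$
of these arcs $I$ are marked. Multiplying by $|\omega|$, summing over $\omega$ and using
\eqref{chi2}, we get
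$$
\sum_{I\in\Sel,\,I\subset J}|I|\le
4\sum_{I\subset J}\Big(|\chi_I-\chi_{\hat I}|+\frac1{N+1}\Big)|I|+2|J|\le22|J| .
$$

To prove (d), suppose that $m_I\ge5L|I|$ for some $I$, so that $\chi_I=1$. The whole
circle is marked, so there is a smallest marked arc $J$ containing $I$. Either $J=I$, or
$[V_J,V_I]$ contains no multiple of $1/2$. In both cases
$|\chi_I-\chi_J|\le V_I-V_J<1/2$, and therefore $J\in\Sel$.
\end{proof}

To a dyadic arc $I$ with midpoint $\xi_I$ we associate the point and the disk
$$
z_I=(1-|I|/2)\,\xi_I,\qquad\Delta_I=\{z:|z-z_I|<(1-|z_I|)/8\}.
$$
These points satisfy \eqref{sep}. For arcs of different lengths it is enough to compare
moduli, and for distinct arcs of the same length $|z_I-z_J|\ge\sin(\pi|I|)\ge2|I|$. Also,
if $J\ne\T$ and $z_I\in Q(J)$, then $I\subset\hat J$. So, by \eqref{carl}, there is an
absolute constant $M$ such that $\{z_I:I\in\Sel\}$ is $M$-admissible for every finite
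family $\Sel$ with property (c). From now on $\eps_0$ and $C_0$ are the constants of
Theorem \ref{interp} for this $M$, and $\eps_1=\min(\eps_0/2,1/8)$. All three are
absolute.

Every perturbation that we make consists in multiplying the boundary values by $\ov h/h$,
where $h\in\Hi$ and $\|h-1\|_\infty<1$. Since $|\sin\arg h|\le|h-1|$,
\begin{equation}\label{arg}
|1-\ov h/h|\le2|h-1| .
\end{equation}

\begin{propos}\label{fixed}
There is an absolute constant $C_1\ge1$ with the following property. If $u$ is a finite
Blaschke product and $0<\eps\le\eps_1$, there are $h\in\Hi$ and a finite Blaschke product
$v$ such that
$$
\|h-1\|_\infty\le\eps,\qquad v=u\ov h/h\ \text{ on }\T,\qquad
\Lambda(v)\le C_1\log(1/\eps).
$$
\end{propos}

\begin{proof}
The space $\K(u)$ is finite dimensional and consists of rational functions without poles
in $\ov\D$. So $X=\{g\in\K(u):\|g\|_\infty\le\eps\}$ is compact and convex. For $g\in X$
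we have $u+g=u\,\ov{(1+g^*)}$ on $\T$, and therefore
$$
v_g=\frac{u+g}{1+g^*}
$$
is a finite Blaschke product, equal on $\T$ to $u\ov h/h$ with $h=1+g^*$. We must find
$g$ for which $\Lambda(v_g)\le C_1\log(1/\eps)$. By Rouch\'e's theorem, $v_g$ has the
same degree as $u$, and its zeros, taken as an unordered list, depend continuously on
$g$. They lie in the compact set $\{z\in\D:|u(z)|\le\eps\}$. Fix $N$ such that
$1-|z|\ge2^{-N}$ on this set. Then $Q(I)$ contains no zero of $v_g$ unless $I\in\Dy_N$.

We need a continuous substitute for $\mu_{v_g}(Q(I))$. Let $\lambda$ be a continuous
nonincreasing function on $[0,\infty)$, equal to $1$ on $[0,1]$ and to $0$ on
$[3/2,\infty)$. Put $\phi_\T=1$, and for the other arcs $I\in\Dy_N$,
$$
\phi_I(re^{2\pi it})=\lambda\Big(\frac{1-r}{|I|}\Big)\,2^N
\int_{|s|\le2^{-N-1}}\mathbf 1_I(e^{2\pi i(t+s)})\,ds .
$$
These functions vanish near the origin when $I\ne\T$, and they are all continuous on
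$\D$. They take values in $[0,1]$, and $\phi_I\ge\phi_{I'}+\phi_{I''}$ if $I',I''$ are
the halves of $I$. Moreover $\phi_I\ge1/2$ on $Q(I)$, and $|a-z_I|\le10|I|$ whenever
$\phi_I(a)\ne0$. Thus
$$
m_I(g)=\sum_{a\in Z(v_g)}(1-|a|)\,\phi_I(a)
$$
satisfies the hypotheses of Lemma \ref{select}, and $\mu_{v_g}(Q(I))\le2m_I(g)$. If
$z\in\ov\Delta_I$ and $\phi_I(a)\ne0$, then $1-|z|^2$ is comparable to $|I|$ and
$|1-\ov az|\le1-|z|^2+|z-a|\le12|I|$. Hence $\sigma(z,a)\ge2c_0(1-|a|)/|I|$ for an
absolute constant $c_0>0$, and Lemma \ref{basic} gives
\begin{equation}\label{small0}
|u+g|\le2|v_g|\le2\exp(-c_0m_I(g)/|I|)\quad\text{on }\ov\Delta_I .
\end{equation}

Let $\Sel(g)$ be the families of Lemma \ref{select} for $L=c_0^{-1}\log(4C_0/\eps)$. By
(b) and \eqref{small0},
\begin{equation}\label{small}
|u+g|\le\frac\eps{2C_0}\quad\text{on }\ov\Delta_I,\ \text{ for every }I\in\Sel(g).
\end{equation}
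In particular $|u|\le2\eps\le\eps_0$ on these disks. For each $I\in\Dy_N$ fix a
unimodular number $\theta_I$, independent of $g$, such that $u(z_I)=\theta_I|u(z_I)|$. By
(c) and Theorem \ref{interp}, for each $g\in X$ there is $f_g\in X$ with
\begin{equation}\label{push}
f_g(z_I)=\theta_I\,\eps/C_0\quad\text{for every }I\in\Sel(g).
\end{equation}
(Take $f_g=0$ if $\Sel(g)$ is empty.)

We now glue the functions $f_g$ as in the proof of Browder's fixed point theorem
\cite{bro}. By (a) and the finiteness of $\Dy_N$, the set
$U_g=\{f\in X:\Sel(f)\subset\Sel(g)\}$ is an open neighborhood of $g$ in $X$. Choose a
finite cover $\{U_{g_k}\}$ of $X$ and a continuous partition of unity $\{\psi_k\}$
subordinate to it. The map
$$
\Phi(g)=\sum_k\psi_k(g)\,f_{g_k}
$$
is continuous from $X$ to $X$. By Brouwer's theorem there is $g\in X$ with $\Phi(g)=g$.

Suppose that $\Sel(g)$ contains an arc $I$. Then $I\in\Sel(g_k)$ whenever $\psi_k(g)>0$,
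so \eqref{push} gives $g(z_I)=\Phi(g)(z_I)=\theta_I\eps/C_0$. Consequently
$$
|u(z_I)+g(z_I)|=|u(z_I)|+\eps/C_0 ,
$$
in contradiction with \eqref{small}. Hence $\Sel(g)$ is empty. By (d),
$\mu_{v_g}(Q(I))\le10L|I|$ for all dyadic arcs $I$, and \eqref{carl} finishes the proof.
\end{proof}

\section{The closure of the interpolating Blaschke products}

For $f\in\Hi$ write
$$
\tau_f(z)=|f(z)|+Df(z).
$$
The Schwarz-Pick lemma and Cauchy's estimate give
\begin{equation}\label{tau}
|\tau_f-\tau_g|\le2\|f-g\|_\infty\qquad\text{and}\qquad\tau_f\le3\,\mathcal Mf .
\end{equation}

Proposition \ref{fixed}, a limit argument and the theorem of Marshall and Stray
\cite{m-s} would already solve Problem \ref{p1}. To obtain a polynomial bound we prove a
quantitative form of their theorem. The idea of separating zeros by Frostman shifts of
subproducts goes back to \cite{m-s}, and the partition used below is that of Mills' lemma
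(see \cite[Ch.~X]{gar}). We treat a bounded number of separated sets one after another,
with rapidly decreasing perturbations, as Donaldson \cite{don} does in his construction
of transverse sections. The next lemma is one step of this process.

\begin{lemma}\label{split}
There is an absolute constant $A\ge18$ with the following property. Let $v$ be a finite
Blaschke product with $\Lambda(v)\le L$, where $L\ge1$, and let $W\subset\D$ satisfy
$\beta(w,w')>4$ for distinct $w,w'\in W$. Then there are $h\in\Hi$ and a finite Blaschke
product $\tilde v$, equal to $v\ov h/h$ on $\T$, such that
\begin{enumerate}
\item[{\rm(1)}] $\|h-1\|_\infty\le e^{-3L}/4$ and $\|v-\tilde v\|_\infty\le e^{-3L}/2$,
\item[{\rm(2)}] $\Lambda(\tilde v)\le AL$,
\item[{\rm(3)}] $\tau_{\tilde v}\ge e^{-AL}$ on $\Omega_w=\{z:\beta(z,w)\le1\}$, for
every $w\in W$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $w\in W$ let $P_w$ be the Blaschke product formed with the zeros $a$ of $v$ such that
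$\beta(a,w)\le2$. Different points $w$ use different zeros, and
$\deg P_w\le\cosh^2(1)\,\Sigma_v(w)\le3L$. The zeros of $v/P_w$ are at pseudohyperbolic
distance at least $\tanh(1/2)>0.46$ from $\Omega_w$. So, by Lemma \ref{basic}, every
subproduct $R$ of $v/P_w$ satisfies
\begin{equation}\label{rest}
|R|\ge e^{-3\Sigma_R}\ge e^{-3L}\quad\text{and}\quad DR\le3\Sigma_R\,|R|
\quad\text{on }\Omega_w .
\end{equation}

Let $W_0$ be the finite set of those $w$ for which $P_w$ is not constant. By \eqref{har},
$\sum_{w'\in W_0}\sigma(w,w')\le e^2\Sigma_v(w)\le e^2L$. Among the partitions of $W_0$
into $\lceil L^2\rceil$ classes, some of which may be empty, choose one that minimizes
the sum of $\sigma(w,w')$ over the pairs of distinct points lying in a common class.
Moving a point $w$ to another class cannot decrease this sum, so
$$
\sum_{w'\ne w,\ w'\text{ in the class of }w}\sigma(w,w')
\le\frac{e^2L}{\lceil L^2\rceil}\le\frac{e^2}L .
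$$
Suppose that $R$ is a product of some of the $P_{w'}$, with $w'\ne w$ in the class of
$w$. For $z\in\Omega_w$ and $a\in Z(P_{w'})$, \eqref{har} gives
$\sigma(z,a)\le e^3\sigma(w,w')$, and hence $\Sigma_R(z)\le3e^5$. With $\kappa=9e^5$,
\eqref{rest} becomes
\begin{equation}\label{class}
|R|\ge e^{-\kappa}\quad\text{and}\quad DR\le\kappa|R|\quad\text{on }\Omega_w .
\end{equation}

For $1\le i\le\lceil3L\rceil$ put $\alpha_i=\exp(-10L-8\kappa i)$. The annuli
$$
\mathcal A_i=\{\zeta:e^{-4\kappa}\alpha_i<|\zeta|<e^{4\kappa}\alpha_i\}
$$
are pairwise disjoint and contained in $\D$. For $w\in W_0$, the function $P_w$ has
$\deg P_w-1<3L$ critical points in $\D$, so we can choose an index $i(w)$ such that
$\mathcal A_{i(w)}$ contains no critical value of $P_w:\D\to\D$. Divide each class into
groups according to the value of $i(w)$. There are at most $8L^3$ nonempty groups. For
each of them, say $G$, let $\alpha_G$ be the common value of $\alpha_{i(w)}$, $w\in G$,
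and set
$$
B_G=\prod_{w\in G}P_w,\qquad\tilde B_G=\frac{B_G-\alpha_G}{1-\alpha_GB_G}.
$$
Define
$$
\tilde v=v\prod_G\frac{\tilde B_G}{B_G},\qquad h=\prod_G(1-\alpha_GB_G).
$$
Then $\tilde v$ is a finite Blaschke product, and $\tilde v=v\ov h/h$ on $\T$. Since
$\sum_G\alpha_G\le8L^3e^{-10L}\le e^{-3L}/8$, we have
$\|h-1\|_\infty\le\exp(\sum_G\alpha_G)-1\le e^{-3L}/4$, and (1) follows from \eqref{arg}.
By (1) and Lemma \ref{basic}, $\mathcal M\tilde v\ge e^{-2L}-e^{-3L}/2\ge e^{-3L}$ on
$\D$. The same lemma then gives $\Lambda(\tilde v)\le18L$, which is (2).

To prove (3), fix $w\in W$ and $z\in\Omega_w$. If $w\notin W_0$, then
$|\tilde v(z)|\ge e^{-3L}/2$ by \eqref{rest} and (1), and we are done. Otherwise $w$
belongs to a group $G$, and we write $B,\tilde B,\alpha$ for
$B_G,\tilde B_G,\alpha_G$. We claim that
\begin{equation}\label{claim}
\tau_{\tilde B}(z)\ge\alpha/4 .
\end{equation}
This is clear if $|B(z)-\alpha|\ge\alpha/2$, so assume that
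$\alpha/2<|B(z)|<3\alpha/2$. We have $B=P_wR$, with $R$ as in \eqref{class}. Hence
$e^{-2\kappa}\alpha<|P_w(z)|<e^{2\kappa}\alpha$, and
$\zeta\mapsto P_w(z)e^{2\kappa\zeta}$ maps $\D$ into $\mathcal A_{i(w)}$. The proper map
$P_w:\D\to\D$ is a covering over this annulus. Therefore there is an analytic function
$\psi:\D\to\D$ with $\psi(0)=z$ and $P_w(\psi(\zeta))=P_w(z)e^{2\kappa\zeta}$.
Differentiating at $0$ and using that $|\psi'(0)|\le1-|z|^2$, we obtain
$DP_w(z)\ge2\kappa|P_w(z)|$. Together with \eqref{class}, this gives
$DB(z)\ge\kappa|B(z)|\ge\alpha$, and so
$$
D\tilde B(z)\ge\frac{1-\alpha}{1+\alpha}\,DB(z)\ge\frac\alpha4 .
$$
This proves \eqref{claim}.

Consider finally the finite Blaschke product $V=\tilde v/\tilde B$. The proof of (1),
with the group $G$ left out, shows that $\|V-v/B\|_\infty\le e^{-3L}/2$. Since $v/B$ is a
subproduct of $v/P_w$, \eqref{rest} yields $|V(z)|\ge e^{-3L}/2$. As $DV\le1$, the
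quotient rule gives $\tau_{\tilde B}(z)\le2\tau_{\tilde v}(z)/|V(z)|^2$. Thus
$\tau_{\tilde v}(z)\ge\alpha e^{-6L}/32$. Because $\alpha\ge e^{-(10+32\kappa)L}$, (3)
holds with $A=20+32\kappa$.
\end{proof}

We can now state and prove our main result.

\begin{theo}\label{main}
There is an absolute constant $C$ with the following property. For every inner function
$u$ and every $0<\eps\le1/2$ there is an interpolating Blaschke product $b$ such that
$\|u-b\|_\infty\le\eps$ and
\begin{equation}\label{trans}
|b(z)|+(1-|z|^2)|b'(z)|\ge\eps^C\quad\text{for all }z\in\D .
\end{equation}
Moreover, $b=u\ov h/h$ almost everywhere on $\T$, where $h\in\Hi$ and
$\|h-1\|_\infty\le\eps/2$.
\end{theo}

\begin{proof}
Take a maximal subset of $\D$ whose points are at mutual hyperbolic distance at least
$1$. Every point of $\D$ is within distance $1$ of this set, and a closed hyperbolic disk
of radius $4$ contains at most $k$ of its points, where $k$ is an absolute constant.
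Coloring the points one at a time, we can split the set into $W_1,\dots,W_k$ so that
distinct points of the same $W_i$ are at distance greater than $4$.

Assume first that $u$ is a finite Blaschke product. Put $\eta=\eps_1\eps\le\eps/8$ and
$L_i=A^{i-1}C_1\log(1/\eta)$ for $i\ge1$, so that $L_i\ge\log(1/\eta)\ge1$. Proposition
\ref{fixed} gives a finite Blaschke product $v_0=u\ov h_0/h_0$ with
$\|h_0-1\|_\infty\le\eta$ and $\Lambda(v_0)\le L_1$. For $i=1,\dots,k$, apply Lemma
\ref{split} to $v_{i-1}$, $L_i$ and $W_i$. We obtain finite Blaschke products
$v_i=v_{i-1}\ov h_i/h_i$ with
$$
\|h_i-1\|_\infty\le e^{-3L_i}/4,\qquad\|v_i-v_{i-1}\|_\infty\le e^{-3L_i}/2,\qquad
\Lambda(v_i)\le L_{i+1},
$$
and $\tau_{v_i}\ge e^{-L_{i+1}}$ on $\Omega_w$ for $w\in W_i$. Let $b=v_k$ and
$h=h_0h_1\cdots h_k$. Then $b=u\ov h/h$ on $\T$. Since
$\sum_i\|h_i-1\|_\infty\le2\eta$, we have $\|h-1\|_\infty\le e^{2\eta}-1\le\eps/2$. Any
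$z\in\D$ lies in $\Omega_w$ for some $i$ and some $w\in W_i$. As
$\|b-v_i\|_\infty\le e^{-3L_{i+1}}$, it follows from \eqref{tau} that
$$
\tau_b(z)\ge e^{-L_{i+1}}-2e^{-3L_{i+1}}\ge\tfrac12e^{-L_{k+1}}
=\tfrac12(\eps_1\eps)^{A^kC_1}\ge\eps^C
$$
for an absolute constant $C$.

Now let $u$ be any inner function. By Carath\'eodory's theorem \cite[I, Thm.~2.1]{gar}
there are finite Blaschke products $u_n$ that tend to $u$ pointwise in $\D$. A bounded
sequence in $\Hi$ that converges pointwise in $\D$ converges weakly in $L^2(\T)$. Since
$\|u_n\|_2=\|u\|_2$, we even have $u_n\to u$ in $L^2$-norm. Let $b^{(n)}$ and $h^{(n)}$
be the functions just constructed for $u_n$. Passing to a subsequence, we can assume that
they converge uniformly on compact subsets of $\D$ to functions $b$ and $h$ in $\Hi$.
Then $\|h-1\|_\infty\le\eps/2$, and $b$ satisfies \eqref{trans}. On $\T$,
$$
b^{(n)}h^{(n)}=u\,\ov{h^{(n)}}+(u_n-u)\,\ov{h^{(n)}} .
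$$
Taking weak limits in $L^2(\T)$ we get $bh=u\ov h$. Hence $b$ is inner, and
$\|u-b\|_\infty\le\eps$ by \eqref{arg}.

If $s$ is a nonconstant singular inner function, then $\inf_\D|s|=0$, and Harnack's
inequality for $-\log|s|$ gives $\mathcal Ms\le|s|^{1/3}$. So $\inf_\D\mathcal Ms=0$. On
the other hand $\mathcal Mb\ge\eps^C/3$, by \eqref{tau} and \eqref{trans}. Thus $b$ has
no singular factor, that is, it is a Blaschke product. At each zero $a$ of $b$,
\eqref{trans} reads $(1-|a|^2)|b'(a)|\ge\eps^C$, so $b$ is interpolating by Carleson's
theorem.
\end{proof}

\section{Consequences and examples}

\subsection{Paths of inner functions}

Theorem \ref{main} solves Problem \ref{p1}, and therefore Problem \ref{p2}. The special
form of $b$ also gives the following strengthening of \cite[Thm.~3.7]{n-s}.

\begin{coro}\label{path}
Let $u$ be inner and $0<\eps\le1/2$. There is a norm continuous path $u_t$,
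$0\le t\le1$, of inner functions such that $u_0=u$, $u_1$ is an interpolating Blaschke
product, and $\|u_t-u\|_\infty\le\eps$ for all $t$. In addition, the segment from $u$ to
$u_1$ lies in $\inni$.
\end{coro}

\begin{proof}
With $b$ and $h$ as in Theorem \ref{main}, put $h_t=1+t(h-1)$ and
$$
u_t=\frac{(1-t)u+t\,bh}{h_t}.
$$
This is a continuous path in $\Hi$ from $u$ to $b$. On $\T$ we have $u_t=u\ov h_t/h_t$,
so $u_t$ is inner, and $\|u_t-u\|_\infty\le\eps$ by \eqref{arg}. Finally,
$|u+t(b-u)|\ge1/2$ almost everywhere on $\T$, so the outer factor of $u+t(b-u)$ is
invertible.
\end{proof}

This answers the two questions from \cite[\S4.4]{n-s} quoted in the Introduction. One
cannot require $u_t$ to be interpolating for all $t>0$. Indeed, by
\cite[Thm.~2.10]{n-s}, an inner function in the little Bloch space lies in the closure of
a component of $\cni$ only if it is a finite Blaschke product.

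\subsection{The rate of approximation}

A Carleson-Newman Blaschke product $u$ has $\Lambda(u)<\infty$. For all the other inner
functions, the price of approximation has one and the same order.

\begin{coro}
Let $u$ be an inner function that is not a Carleson-Newman Blaschke product, and let
$0<\eps\le1/2$. Then
$$
\tfrac12\log\frac1\eps\le
\inf\{\Lambda(b):b\text{ a Blaschke product},\ \|u-b\|_\infty\le\eps\}
\le C'\log\frac1\eps ,
$$
where $C'$ is an absolute constant. Also, $\inf_\D\tau_f\le2\eps$ for every $f\in\Hi$
with $\|u-f\|_\infty\le\eps$.
\end{coro}

\begin{proof}
The product $b$ of Theorem \ref{main} satisfies $\mathcal Mb\ge\eps^C/3$, so Lemma
\ref{basic} gives $\Lambda(b)\le6\log(3\eps^{-C})$. For the other assertions, observe
that either $u$ has a singular factor or it is a Blaschke product with
$\Lambda(u)=\infty$. In both cases $\inf_\D\mathcal Mu=0$. If $\|u-b\|_\infty\le\eps$,
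Lemma \ref{basic} then gives $e^{-2\Lambda(b)}\le\inf_\D\mathcal Mb\le\eps$. The last
statement follows from \eqref{tau}.
\end{proof}

Thus \eqref{trans} is optimal except for the value of $C$. A power of $\eps$ is
unavoidable even if one looks only at the zeros of $b$. For instance, if
$\|z^2-b\|_\infty\le\eps\le1/2$, then $b$ has a zero $a$ by Rouch\'e's theorem, and
$|a|^2\le\eps$. Hence $Db(a)\le2|a|+\eps\le3\sqrt\eps$.

\subsection{Bases of reproducing kernels}

The reproducing kernels of the model space $K_u=H^2\ominus uH^2$ are the functions
$k^u_a(z)=(1-\ov{u(a)}u(z))/(1-\ov az)$, $a\in\D$. The connection between Problem
\ref{p3} and bases of kernels is due to Hru\v{s}\v{c}\"ev, Nikolskii and Pavlov
\cite{hnp}. In our situation the deduction is short, and we include it.

\begin{coro}
Problem \ref{p3} has a positive answer. For every nonconstant inner function $u$ there is
a sequence $\{a_n\}\subset\D$, finite or infinite, such that the normalized kernels
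$k^u_{a_n}/\|k^u_{a_n}\|_2$ form a Riesz basis of $K_u$.
\end{coro}

\begin{proof}
Let $b$ be an interpolating Blaschke product with $\|u-b\|_\infty\le1/4$, and let
$\{a_n\}=Z(b)$. Both $u\ov b$ and $b\ov u$ are within $1/4$ of the constant $1$, which
settles Problem \ref{p3}. If $T_u$ denotes multiplication by $u$ on $H^2$, the orthogonal
projection onto $K_u$ is $\Pi_u=\mathrm{Id}-T_uT_u^*$. Hence $\|\Pi_u-\Pi_b\|\le1/2$. So
$\Pi_u:K_b\to K_u$ and its adjoint $\Pi_b:K_u\to K_b$ are bounded below, and they are
isomorphisms. By the theorem of Shapiro and Shields \cite{s-s}, the normalized Cauchy
kernels $(1-|a_n|^2)^{1/2}/(1-\ov a_nz)$ at the zeros of an interpolating Blaschke
product $b$ form a Riesz basis of $K_b$. Their images under $\Pi_u$ are the functions
$(1-|a_n|^2)^{1/2}k^u_{a_n}$, whose norms lie between $1/2$ and $1$.
\end{proof}

\subsection{Approximation of bounded analytic functions}

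Laroco \cite{lar} proved that $\inni$ is dense in $\Hi$, and Marshall \cite{mar} proved
that the closed unit ball of $\Hi$ is the closed convex hull of the Blaschke products.
Combining each of these results with Theorem \ref{main} we obtain the next corollary. Its
second part sharpens \cite{g-n} and \cite{oy}.

\begin{coro}
The products $bh$, with $b$ an interpolating Blaschke product and $h$ invertible, are
dense in $\Hi$. The closed convex hull of the interpolating Blaschke products is the
closed unit ball of $\Hi$.
\end{coro}

\subsection{Open questions}

Our proof gives a very large exponent $C$ in \eqref{trans}, while the examples above show
only that $C\ge1$. What is the infimum of the admissible exponents?

Since it rests on a fixed point theorem, the proof says little about the position of the
zeros of $b$. It would be interesting to have an explicit construction, in the spirit of
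those in \cite{h-n} and \cite{n-s}.

\end{document}
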